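\documentclass[12pt,a4paper,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\sub}{\subseteq}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{{\bf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vr}{\varrho}
\DeclareMathOperator{\dist}{dist}

\title{Boundary decay and dimension drop of harmonic measure on the
Sierpi\'nski carpet and other fractals\thanks{\emph{2020 MS
Classification:} Primary 60J45; Secondary 28A80, 31E05. \emph{Key words
and phrases:} harmonic measure, stable processes, Sierpi\'nski carpet,
boundary decay, dimension drop.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast harmonic functions of $\Delta^{\alpha/2}$,
$0<\alpha\le2$, vanish at the boundary on a fractal of dimension $d$ and
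walk dimension $d_w$. For parallel sets, and more general level sets, the
mean-square exponent is exactly $\alpha d_w/4$. If $d_w>2$, the harmonic
measure of almost every such set has dimension less than $d-1$. On the
Sierpi\'nski carpet we treat every disc and every half-plane of
irrational slope. The decay is strictly faster than the mean-square one
outside countably many sets of dimension less than $d-1$, and such sets
carry all the harmonic measure.
\end{abstract}

\begin{center}
{\bf R\'esum\'e}
\end{center}
Nous \'etudions la d\'ecroissance au bord des fonctions harmoniques pour
le laplacien et ses puissances fractionnaires sur les fractales.
L'exposant en moyenne quadratique vaut $\alpha d_w/4$. Sur le tapis de
Sierpi\'nski, la d\'ecroissance est plus rapide aux points typiques d'un
cercle ou d'une droite de pente irrationnelle, et la mesure harmonique
subit une chute de dimension.

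\section{Introduction}

The Boundary Harnack Principle says that positive harmonic functions
which vanish on the same part of the boundary do so at the same rate. For
$\Delta^{\alpha/2}$ on the Sierpi\'nski carpet it was proved by St\'os
\cite{St}, for finite unions of cells and $\alpha<2(d-1)/d_w$. Here $d$
is the Hausdorff dimension and $d_w$ is the walk dimension. The principle
is now known for all $\alpha<2$ and arbitrary open sets (\cite{BKK},
\cite{CC}), and for the Laplacian itself in inner uniform domains
\cite{Li}.

These results do not tell what the rate is. In a smooth Euclidean domain
it is $\delta^{\alpha/2}$, where $\delta$ is the distance to the boundary
(\cite{Ku}, \cite{CS}), and for $\alpha=2$ harmonic measure is equivalent
to surface measure, even in Lipschitz domains \cite{Da}. On fractals,
harmonic measure has been computed for special domains in finitely
ramified sets (\cite{OS}, \cite{GQ}). We know of no earlier determination
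of a boundary exponent, and no result on dimension drop, for the carpet.

We prove two theorems. The first holds on any space with a fractional
diffusion. For the level sets of a Lipschitz function which has no local
maxima, in a quantitative sense, the mean-square decay exponent is
$\alpha d_w/4$. The harmonic measure of these sets has, on average,
correlation dimension $d+1-d_w$. If $d_w>2$, its Hausdorff dimension is
less than $d-1$ for almost every level. The second theorem concerns
individual $C^1$ domains in the carpet. At points where the boundary has
irrational slope, it gives a dimension drop for harmonic measure and a
failure of the Hopf lemma for every $\alpha\in(0,2]$.

Dimension drop is classical for irregular boundaries in $\R^N$
(\cite{Ca}, \cite{Bo}; see \cite{Az}, \cite{CT} for recent work), and it
is known for spheres in critical random trees \cite{CL}. Here the
boundary may be a straight line, and the drop is caused by the inequality
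$d_w>2$. In this respect the result resembles the singularity of energy
measures \cite{KM}.

Our method is to compare two measures. One describes where a function of
the path attains its maximum, the other where it sets records. At scale
$r$ the density of the first is the square of the density of the second
times $r^{d_w-2}$, and this prevents the second from being uniform when
$d_w>2$. Using maxima and records to estimate survival probabilities is
an idea from the theory of persistence (\cite{Mo}, \cite{AGP}); its
analytic relative is Hadamard's variational formula. The passage from
non-uniformity to a power gain is Bourgain's \cite{Bo}, in the form used
in \cite{Az} and \cite{CT}. For $\alpha<2$ we replace the second measure
by a reflection argument based on the Ikeda--Watanabe formula. To pass
from almost every boundary to a given one we use a theorem of Shmerkin
\cite{Sh}, much as he does to bound slices of self-similar sets.

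\section{Preliminaries}

Let $F_\infty\sub[0,1]^2$ be the standard Sierpi\'nski carpet and let
$F=\bigcup_{n\ge0}3^nF_\infty$. A \emph{grid square} is a set
$3^{-n}([k,k+1]\times[l,l+1])$ with integers $k,l,n$. If its interior
meets $F$, then its intersection with $F$ is a copy of $F_\infty$, called
a \emph{cell}. Any other grid square in the first quadrant lies in the
closure of a \emph{hole}, that is, of one of the removed open squares.
Distinct holes have disjoint closures, and the sides of a cell belong to
$F$. We equip $F$ with its geodesic metric $\vr$, which satisfies
$|x-y|\le\vr(x,y)\le c|x-y|$, and with the Hausdorff measure $\mu$ of
dimension $d=\log8/\log3$.

More generally, $(M,\vr)$ denotes an unbounded geodesic space whose
closed balls are compact, with a measure such that
$\mu(B(x,r))\asymp r^d$ for all $x$ and $r>0$. We assume that $M$ carries
a \emph{fractional diffusion} $Z$ (cf. \cite{Ba}). This is a
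$\mu$-symmetric diffusion whose transition density is continuous and is
bounded above and below by expressions of the form
\[
c\,t^{-d/d_w}\exp\big(-c'(\vr(x,y)^{d_w}/t)^{1/(d_w-1)}\big),
\qquad t>0 .
\]
Examples are the unbounded Sierpi\'nski gasket and all unbounded
generalized Sierpi\'nski carpets, including the Menger sponge. On $F$ we
take for $Z$ the Brownian motion of \cite{BB}. Then $d_w>2$; numerically
$d_w\approx2.097$.

For $\alpha=2$ put $X=Z$. For $0<\alpha<2$ put $X_t=Z_{\sigma_t}$, where
$\sigma$ is an independent $\alpha/2$-stable subordinator. Throughout,
\[
\beta=\alpha d_w/2 .
\]

Notation and conventions. We write $T_A=\inf\{t\ge0:X_t\in A\}$,
$\tau_D=T_{M\setminus D}$, $u_D(x)=E^x\tau_D$ and
$P^\mu=\int P^x\,d\mu(x)$. Balls $B(x,r)$ are open and refer to $\vr$.
Dimension means Hausdorff dimension. Constants $c$ depend only on $M$,
$\alpha$ and the number $a$ in (\ref{A}) below, unless stated otherwise.
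Constants $C$ may also depend on the sets and functions under
consideration, but not on the scale or on running points. A bounded
function $h$ is \emph{regular $\alpha$-harmonic} in a bounded open set
$U$ if $h(x)=E^xh(X_{\tau_U})$ on $U$.

We use the following standard facts; see \cite{Ba}, \cite{GT} for
$\alpha=2$ and \cite{BSS}, \cite[Example 5.7]{BKK}, \cite{CKW} for
$\alpha<2$. First,
\begin{equation}\label{exit}
E^x\tau_{B(x,r)}\asymp r^\beta,\qquad
P^x[\tau_{B(x,r)}\le t]\le c\,t\,r^{-\beta},
\end{equation}
and for every $b\ge1$ the transition density $p$ of $X$ satisfies
\begin{equation}\label{near}
p(r^\beta,x,y)\ge c(b)\,r^{-d},\qquad \vr(x,y)\le br .
\end{equation}
Next, the Harnack inequality holds: if $h\ge0$ on $M$ is regular
$\alpha$-harmonic in $B(z,2r)$, then $h\asymp h(z)$ on
$\overline B(z,r)$. Finally, for $\alpha<2$ the jump kernel of $X$ is
comparable to $\vr^{-d-\beta}$. Hence the expected number of jumps longer
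than $\ell$ up to a stopping time $T$ is at most $c\ell^{-\beta}E^xT$.
Also, for $g\ge0$ vanishing on $\overline U$, the Ikeda--Watanabe formula
gives
\begin{equation}\label{IW}
E^xg(X_{\tau_U})\asymp E^x\int_0^{\tau_U}\!\!\int_M
\frac{g(y)\,d\mu(y)}{\vr(X_t,y)^{d+\beta}}\,dt,\qquad x\in U .
\end{equation}

On the carpet we also need local symmetry. Let $U$ be the interior of a
square made of grid squares of equal size. A similarity $\iota$ of ratio
$3^k$ is \emph{compatible} with $U$ if it maps these squares to grid
squares, and a square contains a cell of that size exactly when its image
does. The Dirichlet form of $Z$ is the sum of rescaled copies, one for
each cell of a given size, of a single form on $F_\infty$ which has the
symmetries of the square (\cite{BB}, \cite{BBKT}). Therefore a compatible
$\iota$ maps $Z$ killed on leaving $U$ to $Z$ killed on leaving
$\iota U$, with time multiplied by $3^{kd_w}$.

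We now describe our domains. Let $\Omega\sub M$ be bounded and open, and
let $\vp:M\to\R$ be $1$-Lipschitz. Put
\[
D_s=\{x\in\Omega:\vp(x)<s\},\qquad V(x,r)=u_{D_{\vp(x)+r}}(x).
\]
Thus $V(x,r)$ is the mean exit time from a point lying $r$ below the
boundary level. It is nondecreasing in $r$. We say that $\vp$ has the
\emph{ascent property} on $\Omega$ if there are $a\ge1$ and $r_0>0$ such
that for all $z\in\Omega$ and $0<r<r_0$ there is $y\in M$ with
\begin{equation}\label{A}
\vr(y,z)\le ar,\qquad \vp(y)\ge\vp(z)+r .
\end{equation}
For example, if $Y$ is any nonempty closed set and $\dist(\Omega,Y)>0$,
then $\vp=-\dist(\cdot,Y)$ has this property with $a=1$. Its level sets
bound the parallel sets of $Y$.

For $\alpha=2$ let $\omega^x_D(E)=P^x[\tau_D<\infty,\,X_{\tau_D}\in E]$
be the harmonic measure, and define measures on $\Omega$ by
\[
\omega_s(E)=\int_{D_s}\omega^x_{D_s}(E)\,d\mu(x),\qquad
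\nu=\int_\R\omega_s\,ds .
\]
Since $\omega_s$ is carried by $\Omega\cap\{\vp=s\}$, the measure $\nu$
is finite.

\begin{rem*}
If $D$ is open and $D\cap\Omega=D_s$, then
\begin{equation}\label{ac}
\omega^x_D|_\Omega\ll\omega_s\qquad\text{for every }x\in D .
\end{equation}
Indeed, a path which leaves $D$ at a point of $\Omega$ stays in $D_s$
from some positive rational time until it exits. At a fixed positive time
the law of $X$ is absolutely continuous, so (\ref{ac}) follows from the
Markov property. Thus statements on null sets and carriers of $\omega_s$
apply to harmonic measure with any pole.
\end{rem*}

Finally, we quote Shmerkin's theorem \cite[Theorem 6.2 and Lemma
1.7]{Sh} in the case that we need.

\begin{lem}\label{Lsh}
Let $N\ge2$ and let $W$ be a finite set. Let $t_w\in\R$, and let
$(p_w)_{w\in W}$ be a probability vector with $0<p_w\le1/N$. Suppose that
for some $\delta>0$ and infinitely many $n$, the sums
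$\sum_{j=1}^nN^{1-j}t_{w_j}$ of distinct words $w_1\ldots w_n$ differ by
at least $\delta^n$. Let $\lambda$ be the law of
$\sum_{j\ge1}N^{1-j}t_{w_j}$, where the $w_j$ are independent with law
$(p_w)$. Then for every $\eta>0$ we have $\lambda(I)\le|I|^{1-\eta}$ for
all sufficiently short intervals $I$.
\end{lem}

The bound on $p_w$ gives $\sum p_w^q\le N^{1-q}$, so that Shmerkin's
formula for the $L^q$ dimension of $\lambda$ yields $1$ for every $q>1$.

\section{Boundary decay and dimension drop}

Here are the main results.

\begin{thm}\label{T1}
Let $\vp$ have the ascent property on $\Omega\sub M$, and let $B$ be a
ball with $\overline B\sub\Omega$. The comparisons below hold for small
$r$, with constants independent of $r$.
\begin{itemize}
\item[(a)] For every $\alpha\in(0,2]$,
\[
\Big(\int_BV(x,r)^2\,d\mu(x)\Big)^{1/2}\asymp r^{\alpha d_w/4}.
\]
\item[(b)] If $\alpha=2$, then $\int_BV(x,r)\,d\mu(x)\asymp r^{d_w-1}$
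and
\[
r^{-d}\int_\R\int_B\omega_s(B(x,r))^2\,d\mu(x)\,ds\asymp r^{d+1-d_w}.
\]
For almost every $s$, the measure $\omega_s$ vanishes on all sets of
dimension less than $d+1-d_w$.
\item[(c)] If $\alpha=2$ and $d_w>2$, there is $\eps=\eps(M,a)>0$ such
that $\omega_s$ is carried by a set of dimension at most $d-1-\eps$, for
all $s$ outside a set of dimension at most $1-\eps$.
\end{itemize}
\end{thm}

For the second theorem put
\[
\gamma=\alpha d_w/4\quad\text{if }\alpha<2,\qquad
\gamma=d_w-1\quad\text{if }\alpha=2 .
\]
On the carpet $d_w-1>d_w/2$, so $\gamma$ is never smaller than the
mean-square exponent.

\begin{thm}\label{T2}
Let $\alpha\in(0,2]$, $\Phi\in C^1(\R^2)$ and
$D=\{x\in F:\Phi(x)<0\}$. Let $\Gamma$ be the set of
$\xi\in F\setminus\{0\}$ such that $\Phi(\xi)=0$ and the two components
of $\nabla\Phi(\xi)$ are linearly independent over the rationals. There
is a set $\Gamma_0\sub\Gamma$, which is a countable union of sets of
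dimension less than $d-1$, with the following properties.
\begin{itemize}
\item[(a)] For each $\xi\in\Gamma\setminus\Gamma_0$ there is $\eps>0$
such that
\[
h(x)=O\big(\vr(x,\xi)^{\gamma+\eps}\big),\qquad x\to\xi,
\]
whenever $h$ is bounded and, for some $R>0$, is regular
$\alpha$-harmonic in $D\cap B(\xi,R)$ and vanishes on
$B(\xi,R)\setminus D$.
\item[(b)] If $\alpha=2$, then $\omega^x_D(\Gamma\setminus\Gamma_0)=0$
for all $x\in D$.
\end{itemize}
If $\Phi$ is affine, then $\Gamma_0$ has dimension less than $d-1$ and
$\eps$ does not depend on $\xi$.
\end{thm}

\begin{rem*}
For a Euclidean disc, $\Gamma$ contains all but countably many boundary
points. By Marstrand's slicing theorem \cite[Chapter 10]{Ma} and
self-similarity, almost every line which meets $F$ does so in a set of
dimension $d-1\approx0.893$. On almost every line, harmonic measure has
dimension strictly smaller than this, but not smaller than
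$d+1-d_w\approx0.796$ (see Lemma \ref{Lcarpet} for the ascent property).
\end{rem*}

We begin with lemmas valid in any $M$.

\begin{lem}\label{Lhit}
Let $D$ be bounded and open, and let $B(z,4r)\sub D$.
\begin{itemize}
\item[(i)] $u_D(x)\asymp u_D(z)\ge cr^\beta$ for $x\in\overline B(z,2r)$.
\item[(ii)] $P^\mu[T_{B(z,r)}<\tau_D]\le c\,r^{d-\beta}u_D(z)$.
\item[(iii)] If $D$ is disjoint from a ball $B(y,r)$ with
$\vr(y,z)\le br$, then
\[
P^\mu[T_{B(z,r)}<\tau_D]\ge c(b)\,r^{d-\beta}u_D(z).
\]
\end{itemize}
\end{lem}

\begin{proof}
We have $u_D=u_{B(z,4r)}+h$, where $h\ge0$ is regular $\alpha$-harmonic
in $B(z,4r)$. So (i) follows from (\ref{exit}) and the Harnack
inequality. By symmetry of $X$,
\begin{equation}\label{occ}
\int_Au_D\,d\mu=E^\mu\int_0^{\tau_D}\ind_A(X_t)\,dt .
\end{equation}
Take $A=B(z,2r)$. Once in $\overline B(z,r)$, the process spends an
expected time at least $cr^\beta$ in $A$ before $\tau_D$. Together with
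(i), this gives (ii).

Now take $A=B(z,r)$ and let
$m=\sup_xE^x\int_0^{\tau_D}\ind_A(X_t)\,dt<\infty$. By the strong Markov
property it suffices to take the supremum over $\overline A$. By
(\ref{near}), the process started in $\overline A$ is in $B(y,r)$ at time
$r^\beta$ with probability at least $c_1=c_1(b)$. Hence
$m\le r^\beta+(1-c_1)m$. The right-hand side of (\ref{occ}) is therefore
at most $c_1^{-1}r^\beta P^\mu[T_A<\tau_D]$, and (iii) follows from (i).
\end{proof}

Applying (i) to $D_{\vp(y)+4r}$ we obtain
\begin{equation}\label{shift}
V(x,r)\le c\,V(y,4r)\qquad\text{if }\vr(x,y)\le r
\text{ and }B(y,4r)\sub\Omega .
\end{equation}

The next lemma is the key to both theorems.

\begin{lem}\label{Lkey}
Assume (\ref{A}). There are a finite measure $\pi$ on $M$ and
$\Lambda=\Lambda(M,\alpha,a)\ge4$ such that, if $B(z,\Lambda r)\sub\Omega$
and $\Lambda r<r_0$, then
\begin{equation}\label{pi}
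c^{-1}\pi(B(z,r/4))\le r^{d-\beta}V(z,r)^2\le c\,\pi(B(z,\Lambda r)).
\end{equation}
If $\alpha=2$, then also
\begin{align}
\omega_s(B(z,r/4))&\le c\,r^{d-d_w}V(z,r),&& s\in\R,\label{omup}\\
\omega_s(B(z,\Lambda r))&\ge c^{-1}r^{d-d_w}V(z,r),&&
4r\le s-\vp(z)\le5r,\label{omlow}
\end{align}
and
\begin{equation}\label{nu}
c^{-1}\nu(B(z,r/4))\le r^{d+1-d_w}V(z,r)\le c\,\nu(B(z,\Lambda r)).
\end{equation}
Inequality (\ref{omup}) needs only $B(z,r)\sub\Omega$, and not (\ref{A}).
\end{lem}

\begin{proof}
Consider pairs consisting of a path and a time $t<\tau_\Omega$, with the
measure $P^\mu\otimes dt$. Its total mass is
$\int u_\Omega\,d\mu<\infty$. For such a pair let $t'$ be the first time
at which the running supremum of $\vp(X)$ reaches its value at $t$. At
least one of the points $X_{t'}$, $X_{t'-}$ maximizes $\vp$ on the
closure of $X([0,t])$. Call the first one which does the \emph{peak}, and
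let $\pi$ be the image of our measure under the peak. By the strong
Markov property, for a ball $A$ and an open set $D\sub\Omega$ the pairs
with $T_A\le t\le\tau_D$ have measure
\begin{equation}\label{pairs}
E^\mu[u_D(X_{T_A});\,T_A<\tau_D].
\end{equation}

Let $A=B(z,r/4)$ and $D=D_{\vp(z)+r}$. If the peak is in $A$, then on
$[0,t]$ the path visits $A$ and stays in $D$. So $\pi(A)$ is at most
(\ref{pairs}), and Lemma \ref{Lhit}(i),(ii) gives the first inequality in
(\ref{pi}).

For the second, put $s=\vp(z)+r$, $b=4a+4$ and $D=D_s\cup B(z,br)$.
Choose $y$ with $\vr(y,z)\le2ar$ and $\vp(y)\ge\vp(z)+2r$, and let
$A=B(y,r)$. Then $\vp>s$ on $A$ and $B(y,4r)\sub D$. If $T_A<t<\tau_D$,
the peak belongs to $\overline D\cap\{\vp>s\}$, hence to
$\overline B(z,br)$. Thus $\pi(\overline B(z,br))$ is at least
(\ref{pairs}). Apply (\ref{A}) at $z$ with $(b+1)r$ in place of $r$. The
ball of radius $r$ about the resulting point lies in
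$\{\vp>\vp(z)+br\}$, so it is disjoint from $D$. By Lemma
\ref{Lhit}(i),(iii),
\[
\pi(\overline B(z,br))\ge c\,r^{d-\beta}u_D(y)^2
\ge c\,r^{d-\beta}u_D(z)^2\ge c\,r^{d-\beta}V(z,r)^2 .
\]

Let $\alpha=2$. A path which leaves $D_s$ at a point of $B(z,r/4)$ hits
this ball before leaving $D_{\vp(z)+r}$, since necessarily
$|s-\vp(z)|<r/4$. So (\ref{omup}) follows from Lemma \ref{Lhit}(ii).

Let $4r\le s-\vp(z)\le5r$. By (\ref{A}) there is a ball $B(y,r)$ disjoint
from $D_s$ with $\vr(y,z)\le6ar$. The process started in
$\overline B(z,r)$ is in $B(y,r)$ at time $r^{d_w}$ with probability at
least $c_1>0$. By (\ref{exit}) it leaves $B(z,\Lambda r)$ by that time
with probability at most $c_1/2$, if $\Lambda$ is large. Hence
\[
\omega_s(B(z,\Lambda r))\ge\tfrac12c_1P^\mu[T_{B(z,r)}<\tau_{D_s}],
\]
and Lemma \ref{Lhit}(iii) gives (\ref{omlow}). Integration in $s$ yields
(\ref{nu}).
\end{proof}

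We say that a measure $\lambda$ is \emph{$(K,\eta)$-flat} on $B(z,R)$ if
for some $\theta>0$
\[
K^{-1}\theta t^d\le\lambda(B(x,t))\le K\theta t^d,\qquad
x\in B(z,R/2),\quad\eta R\le t\le R/2 .
\]
We call $\lambda$ \emph{nowhere flat} if for every $K$ there is
$\eta=\eta(K)\in(0,1/2)$ such that $\lambda$ is not $(K,\eta)$-flat on
any ball $B(z,R)\sub\Omega$ with $R<r_0$. The following two lemmas are
versions of the argument in \cite{Bo}.

\begin{lem}\label{Lbou}
Let $\lambda$ be finite and nowhere flat. There is $\eps>0$, depending
only on $M$ and the function $\eta(\cdot)$, such that for every compact
$E\sub\Omega$ and small $r$,
\[
\int_E\lambda(B(x,r))^{1/2}\,d\mu(x)\le Cr^{d/2+\eps}.
\]
\end{lem}

\begin{proof}
Take nested Borel partitions of $M$ into cubes, so that a cube of
generation $k$ contains a ball, and is contained in a ball, of radius
comparable to $\delta^k$; here $\delta=\delta(M)\in(0,1)$
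(\cite[Theorem 2.2]{HK}). Let $Q\sub\Omega$ be a small cube with
$\theta=\lambda(Q)/\mu(Q)>0$, and let $Q_i$ be its descendants $m$
generations later. Suppose that all ratios $\lambda(Q_i)/\mu(Q_i)$ lie in
$[\theta/2,2\theta]$. Then $\lambda$ is $(K,c\delta^m)$-flat on the ball
contained in $Q$, with $K=K(M)$. We fix $m$ so large that this is
impossible.

Put $x_i=\lambda(Q_i)/\lambda(Q)$ and $y_i=\mu(Q_i)/\mu(Q)$. Then
$y_i\ge c\delta^{md}$, and $x_i/y_i\notin[1/2,2]$ for some $i$. Hence
\[
\sum_i\sqrt{x_iy_i}=1-\frac12\sum_i(\sqrt{x_i}-\sqrt{y_i})^2
\le1-c\,\delta^{md}.
\]
By iteration, $\sum\sqrt{\lambda(Q)\mu(Q)}\le C\delta^{\eps k}$, where the
sum is over the cubes of generation $k$ meeting a fixed small
neighbourhood of $E$. For $r\asymp\delta^k$, each ball of radius $r$
meets boundedly many of these cubes. So the integral is at most
$Cr^d\sum\sqrt{\lambda(Q)}\le Cr^{d/2+\eps}$.
\end{proof}

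\begin{lem}\label{Ldim}
Let $\omega$ be a finite measure, $0<\kappa<1$ and $t\in\R$, and let
$r_n\to0$ be a geometric sequence. Suppose that for all large $n$ a Borel
set $E$ has a finite cover by Borel sets $Q$ of diameter at most $Cr_n$
with
\[
\sum_Q\omega(Q)^\kappa\le Cr_n^{-(1-\kappa)t}.
\]
Then $\omega|_E$ is carried by a set of dimension at most $t$ (the empty
set if $t<0$).
\end{lem}

\begin{proof}
Fix $\eta>0$. The sets with $\omega(Q)\le r_n^{t+\eta}$ have total mass
at most $Cr_n^{(1-\kappa)\eta}$, which is summable. So $\omega$-almost
every point of $E$ lies in one of the remaining sets for all large $n$.
There are at most $Cr_n^{-t-\kappa\eta}$ of those. This gives a carrier
of dimension at most $t+\kappa\eta$. Intersect over a sequence
$\eta\to0$.
\end{proof}

\begin{lem}\label{Lnu}
Assume (\ref{A}), $\alpha=2$ and $d_w>2$. There is $\eps=\eps(M,a)>0$
such that for every compact $E\sub\Omega$ and small $r$,
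\[
\int_EV(x,r)^{1/2}\,d\mu(x)\le Cr^{(d_w-1+\eps)/2}.
\]
\end{lem}

\begin{proof}
By (\ref{nu}) and Lemma \ref{Lbou} it is enough to show that $\nu$ is
nowhere flat. Suppose that it is $(K,\eta)$-flat on $B(z,R)\sub\Omega$,
with $R<r_0$ and $\eta<1/(8\Lambda)$. Constants may now depend on $K$.
By (\ref{nu}),
\[
V(x,t)\asymp\theta t^{d_w-1},\qquad
x\in B(z,R/2),\quad4\eta R\le t\le R/(2\Lambda).
\]
With $t=R/(2\Lambda)$, (\ref{pi}) gives
$\pi(B(z,R/2))\ge c\,\theta^2R^{d+d_w-2}$. With $t=4\eta R$ it gives
$\pi(B(x,\eta R))\le c\,\theta^2(\eta R)^{d+d_w-2}$ for $x\in B(z,R/2)$.
Since $c\eta^{-d}$ such balls cover $B(z,R/2)$, we get
$1\le c\,\eta^{d_w-2}$. This fails for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By (\ref{pi}) and Lemma \ref{Lhit}(i), $\pi$ charges every ball in
$\Omega$. So Fubini's theorem gives
$\int_B\pi(B(x,r))\,d\mu(x)\asymp r^d$ for small $r$, and (a) follows
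from (\ref{pi}). In the same way (\ref{nu}) gives the first formula in
(b).

Since $\omega_s(B(x,r))=0$ for $|s-\vp(x)|\ge r$, we deduce from
(\ref{omup}) and (\ref{omlow}) that
\[
c^{-1}V(x,r/\Lambda)^2\le r^{2d_w-2d-1}\int_\R\omega_s(B(x,r))^2\,ds
\le c\,V(x,4r)^2 .
\]
Together with (a), this proves the second formula. If $E\sub B$ is
compact and $r$ is small, then
\[
(\omega_s\times\omega_s)\{(y,y')\in E\times E:\vr(y,y')<r/2\}
\le c\,r^{-d}\int_B\omega_s(B(x,r))^2\,d\mu(x).
\]
Summing over dyadic $r$, we find for $0<t<d+1-d_w$ that
\[
\int_\R\int_E\int_E\vr(y,y')^{-t}\,d\omega_s(y)\,d\omega_s(y')\,ds<\infty.
\]
A measure of finite $t$-energy vanishes on sets of dimension less than
$t$. Taking countably many $B$, $E$ and $t$ completes the proof of (b).

For (c), let $\eps$ be as in Lemma \ref{Lnu} and let $E\sub\Omega$ be
compact. For $r=2^{-n}$ let ${\cal N}$ be a maximal $r$-separated subset
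of $E$, and put $m(z)=\sup_s\omega_s(B(z,r))^{1/2}$. Let $E'\sub\Omega$
be a compact neighbourhood of $E$. By (\ref{omup}), (\ref{shift}) and
Lemma \ref{Lnu}, for large $n$,
\[
\sum_{z\in{\cal N}}m(z)\le Cr^{(d-d_w)/2-d}\int_{E'}V(x,16r)^{1/2}\,d\mu(x)
\le Cr^{-(d+1-\eps)/2}.
\]
Let $m_j$ be the sum of $m(z)$ over $z\in{\cal N}$ with
$|\vp(z)-jr|\le2r$. Put $t=d-1-\eps/2$, and call the interval
$[jr,(j+1)r]$ \emph{bad} if $m_j>r^{-t/2}$. Each $z$ contributes to at
most five sums, so there are at most $Cr^{-1+\eps/4}$ bad intervals. The
levels which lie in a bad interval for infinitely many $n$ form a set of
dimension at most $1-\eps/4$. For any other $s$ and all large $n$,
\[
\sum_{z\in{\cal N}}\omega_s(B(z,r))^{1/2}\le r^{-t/2}.
\]
Apply Lemma \ref{Ldim} with $\kappa=1/2$ and exhaust $\Omega$ by compact
sets. This proves (c) with $\eps/4$.
\end{proof}

Theorem \ref{T2} requires three more lemmas. The first does not use
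(\ref{A}). For jump processes, estimates of this kind form one half of
the Boundary Harnack Principle (cf. \cite{BKK}). We give a proof which
also covers $\alpha=2$.

\begin{lem}\label{Lloc}
For every stopping time $T$,
\begin{equation}\label{esc}
P^z[\tau_{B(z,\ell)}\le T]\le c\,\ell^{-\beta}E^zT .
\end{equation}
If $B(z,\ell)\sub\Omega$ and $0<r\le\ell$, then
\begin{equation}\label{loc}
V(z,r)\le c_*\,\ell^{-\beta}\,V(z,\ell)\,
E^z\tau_{B(z,\ell/4)\cap\{\vp<\vp(z)+r\}},
\end{equation}
where $c_*\ge1$ depends only on $M$ and $\alpha$.
\end{lem}

\begin{proof}
For $k\ge0$ let $\tau_k$ be the exit time from
$B(z,\ell/2+2^{-k-1}\ell)$, and put $a_k=P^z[\tau_k\le T]$ and
$\ell_k=2^{-k-3}\ell$. Fix $b>0$. If $\tau_k\le T$, then
$\tau_{k+1}\le T$ and one of three things happens:
\begin{itemize}
\item there is a jump longer than $\ell_k$ up to time $T$;
\item $T>b\ell_k^\beta$;
\item after $\tau_{k+1}$ the process leaves $B(X_{\tau_{k+1}},\ell_k)$
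within time $b\ell_k^\beta$.
\end{itemize}
By (\ref{exit}) and the strong Markov property,
\[
a_k\le c(1+b^{-1})\ell_k^{-\beta}E^zT+c\,b\,a_{k+1}.
\]
Choose $b$ with $cb\le2^{-\beta-1}$ and iterate to get (\ref{esc}).

Now let $D=D_{\vp(z)+r}$, $D'=D_{\vp(z)+\ell}$ and
$T=\tau_{D\cap B(z,\ell/4)}$. Then
\[
V(z,r)=E^zT+E^zu_D(X_T).
\]
The first term is bounded as required, since $V(z,\ell)\ge c\ell^\beta$.
Next, $u_D(X_T)=0$ unless $\tau_{B(z,\ell/4)}\le T$. On $B(z,\ell/2)$ we
have $u_D\le u_{D'}\le cV(z,\ell)$ by Lemma \ref{Lhit}(i). So (\ref{esc})
takes care of the event $\{X_T\in B(z,\ell/2)\}$. The remaining event is
possible only for $\alpha<2$. By (\ref{IW}) it contributes at most
$cI\,E^zT$, where
\[
I=\int_{M\setminus B(z,\ell/2)}u_{D'}(y)\,\vr(z,y)^{-d-\beta}\,d\mu(y).
\]
By (\ref{IW}) again,
$V(z,\ell)\ge E^zu_{D'}(X_{\tau_{B(z,\ell/4)}})\ge c\,\ell^\beta I$.
\end{proof}

From now on $M=F$. For $\alpha<2$ the process $X$ depends on the whole
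carpet, but its exit times are local up to a constant.

\begin{lem}\label{Ltr}
Let $U$ be a square of side $L$ and let $\iota$ be a similarity of ratio
$3^k$ compatible with $U$. If $H\sub F\cap U$ is open and its Euclidean
distance from $\partial U$ is at least $L/5$, then
\[
E^{\iota x}\tau_{\iota H}\asymp3^{k\beta}E^x\tau_H,\qquad x\in H .
\]
\end{lem}

\begin{proof}
For $\alpha=2$ there is equality. Let $\alpha<2$. Denote by $\zeta$ the
exit time of $Z$ from $U$, and put $\zeta'=\inf\{t:\sigma_t\ge\zeta\}$.
Before $\zeta'$, the process $X$ is the subordinate killed diffusion
(cf. \cite{SV}). Hence $E^x[\tau_H\wedge\zeta']$ is multiplied by exactly
$3^{k\beta}$ under $\iota$. It remains to show that
$E^x\tau_H\le c\,E^x[\tau_H\wedge\zeta']$.

Almost surely $\sigma$ passes the level $\zeta$ by a jump, and its L\'evy
measure gives mass $cy^{-\alpha/2}$ to $[y,\infty)$. The compensation
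formula for $\sigma$ and the Markov property of $Z$ yield
\[
P^x[\zeta'\le\tau_H]
=c\,E^x\int_0^{\tau_H\wedge\zeta'}E^{X_t}[\zeta^{-\alpha/2}]\,dt .
\]
For $y\in H$ we have $P^y[\zeta\le t]\le ctL^{-d_w}$, by (\ref{exit})
applied to $Z$. Since $\alpha/2<1$, this implies
$E^y[\zeta^{-\alpha/2}]\le cL^{-\beta}$. Also $u_H\le cL^\beta$. The
process $X$ is strong Markov in the filtration generated by $\sigma$ up
to $t$ and $Z$ up to $\sigma_t$, in which $\zeta'$ is a stopping time.
Therefore
\[
E^x\tau_H\le E^x[\tau_H\wedge\zeta']+cL^\beta P^x[\zeta'\le\tau_H]
\le c\,E^x[\tau_H\wedge\zeta'].\qedhere
\]
\end{proof}

\begin{lem}\label{Lcarpet}
Let $\vp(x)=v\cdot x$, where $|v|\le1$ and $v_1v_2\ne0$, and let
$0\notin\overline\Omega$. Then (\ref{A}) holds with $a=a(v)$. Moreover,
there is $\eps=\eps(v,\alpha)>0$ such that for every compact
$E\sub\Omega$ and small $r$,
\[
\int_EV(x,r)^{1/2}\,d\mu(x)\le Cr^{(\gamma+\eps)/2}.
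\]
\end{lem}

\begin{proof}
Let $z$ belong to a cell $S$ of side $L$ which does not contain $0$.
Consider the horizontal and the vertical neighbour of its square in the
directions in which $\vp$ increases. At least one of them contains a cell
of side $L$. Indeed, they share a vertex, so if both lay in closures of
holes, they would lie in the closure of one hole, and so would the square
of $S$. If one of them is outside the quadrant, the other is adjacent to
an axis and lies inside the quadrant, so it contains such a cell. At a
suitable vertex $y$ of this cell we have
$\vp(y)\ge\vp(z)+L\min(|v_1|,|v_2|)$ and $\vr(y,z)\le cL$. This proves
(\ref{A}).

For $\alpha=2$ the estimate is Lemma \ref{Lnu}. Let $\alpha<2$. We show
that $\pi$ is nowhere flat. Then (\ref{pi}) and Lemma \ref{Lbou} give
\begin{equation}\label{L1}
\int_EV(x,r)\,d\mu(x)\le Cr^{\beta/2+\eps},
\end{equation}
and the Cauchy--Schwarz inequality finishes the proof.

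Suppose that $\pi$ is $(K,\eta)$-flat on $B(z,R)\sub\Omega$, with $R<r_0$
and $\eta$ small. Constants may now depend on $K$ and $v$. Put
$t=4\eta R$. By (\ref{pi}) there is $\theta>0$ such that
\begin{equation}\label{flat}
V(x,\ell)\asymp\theta\ell^{\beta/2},\qquad
x\in B(z,R/2),\quad t\le\ell\le R/(2\Lambda).
\end{equation}
We obtain a contradiction by comparing points on opposite sides of a
hole.

Take a cell $S\sub B(z,R/2)$ of side $L\asymp R$. Choose coordinates in
which its square is $[0,L]^2$ and $v_2>0$. Let
$\iota(x_1,x_2)=(x_1,L-x_2)$ and $y=(4L/9,L/3)$. The point $y$ is on the
lower side of the central hole of $S$. So every $x\in B(y,L/9)$ has
$x_2\le y_2$, and
\[
\vp(\iota x)-\vp(\iota y)=\vp(x)-\vp(y)+2v_2(y_2-x_2)\ge\vp(x)-\vp(y).
\]
Consequently,
\[
H=\{x\in B(y,L/9):\vp(\iota x)<\vp(\iota y)+t\}
\]
is contained in $D=D_{\vp(y)+t}$.

Consider the numbers $\ell=3^{-k}L$, $k\ge2$, satisfying
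$2t/v_2\le\ell\le R/(2\Lambda)$. There are $n$ of them, where
$n\to\infty$ as $\eta\to0$, uniformly in $z$ and $R$. Apply (\ref{loc})
and (\ref{flat}) at $\iota y$, and then Lemma \ref{Ltr} with
$U=(0,L)^2$. We get
\begin{equation}\label{mirror}
E^y\tau_{H\cap B(y,\ell/4)}
\ge c\,\ell^\beta\,\frac{V(\iota y,t)}{V(\iota y,\ell)}
\ge c\,\ell^\beta(t/\ell)^{\beta/2}.
\end{equation}
The point $y-(0,\ell)$ lies on a side of a cell, so it is in $F$. Let
$B_\ell$ be the ball of radius $v_2\ell/4$ about it. These balls are
pairwise disjoint and contained in $S$. For $x\in B_\ell$,
\[
\vp(\iota x)-\vp(\iota y)\ge\tfrac34v_2\ell>t,\qquad
\vp(x)-\vp(y)\le-\tfrac34v_2\ell .
\]
The first inequality shows that $B_\ell$ is disjoint from $\overline H$.
The second and (\ref{flat}) give
$u_D(x)\ge V(x,v_2\ell/2)\ge c\,\theta\ell^{\beta/2}$ on $B_\ell$. By
(\ref{IW}) and (\ref{mirror}),
\[
P^y[X_{\tau_H}\in B_\ell]\ge c\,\ell^{-\beta}E^y\tau_{H\cap B(y,\ell/4)}
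\ge c\,(t/\ell)^{\beta/2}.
\]
Summing over $\ell$,
\[
V(y,t)\ge E^yu_D(X_{\tau_H})\ge c\,n\,\theta t^{\beta/2}.
\]
For small $\eta$ this contradicts (\ref{flat}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Lemma \ref{Lcarpet} is an average over all levels, and we have to pass to
one level. In Step 1 we attach to each subcell a weight which controls
the decay of $V$ and does not depend on the level. The weights define a
self-similar measure. In Step 2 we show that this measure gives little
mass to neighbourhoods of the boundary. Step 3 combines these facts into
the estimate (\ref{main}), from which Step 4 derives both assertions.

Fix $\xi_0\in\Gamma$. After multiplying $\Phi$ by a positive constant we
may assume that $v=\nabla\Phi(\xi_0)$ has length $1/2$. Put
$\psi(x)=v\cdot x$, let $\eps$ be given by Lemma \ref{Lcarpet}, and set
$\kappa=\min(1/2,(d-1)/(2\beta))$.

{\sc Step 1.} Let $N$ be a large power of $3$, and let $W$ be the set of
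the $N^d$ cells of side $1/N$ in $F_\infty$. For a cell $S$ and $w\in W$
denote by $S_w$ the corresponding subcell of $S$, and similarly for words
in $W$. Call a cell of side $L$ \emph{admissible} if the concentric
closed square of side $3L$ does not contain $0$. Subcells of an
admissible cell are admissible. Define
\[
f(w)=\sup L^{-\beta}E^z\tau_{B(z,L/4)\cap\{\psi<\psi(z)+2L/N\}},
\]
where the supremum is over all admissible cells $S$, of any side $L$, and
all $z\in S_w$. By (\ref{exit}), $c^{-1}N^{-\beta}\le f(w)\le c$. We
claim that, with $C$ independent of $N$,
\begin{equation}\label{weights}
N^{-d}\sum_{w\in W}f(w)^\kappa\le CN^{-\kappa(\gamma+\eps)}.
\end{equation}

There are finitely many patterns of cells in the $3\times3$ block of
squares around an admissible cell. Choose representatives
$S^1,\ldots,S^J$, of sides $L_1,\ldots,L_J$. Let $\Omega'$ be the union
of their open $L_i/2$-neighbourhoods, and let $V'$ be the function $V$
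for $\psi$ and $\Omega'$. Each block is taken to one of the chosen ones
by a compatible map $x\mapsto3^kx+b$. This map multiplies increments of
$\psi$, and radii of the balls in the definition of $f$, by $3^k$. By
Lemma \ref{Ltr} and (\ref{shift}),
\[
f(w)\le C\max_i\sup_{z\in S^i_w}V'(z,2L_i/N)
\le C\max_i\inf_{x\in S^i_w}V'(x,C/N).
\]
Hence, by Lemma \ref{Lcarpet},
\[
N^{-d}\sum_wf(w)^{1/2}\le C\sum_i\int_{S^i}V'(x,C/N)^{1/2}\,d\mu(x)
\le CN^{-(\gamma+\eps)/2}.
\]
Since $\kappa\le1/2$, Jensen's inequality gives (\ref{weights}).

Put $\Sigma=\sum_wf(w)^\kappa$ and $p_w=f(w)^\kappa/\Sigma$. The bounds
on $f$ give $p_w\le cN^{\kappa\beta-d}\le cN^{-(d+1)/2}$. As $d>1$, we
can fix $N$ so large that
\begin{equation}\label{fixN}
p_w\le1/N,\qquad c_*^\kappa\,\Sigma\le N^{d-\kappa(\gamma+3\eps/4)},
\end{equation}
where $c_*$ is the constant in (\ref{loc}).

{\sc Step 2.} Let $t_w$ be the value of $\psi$ at the lower left vertex
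of $w$. We check the separation required in Lemma \ref{Lsh}. For distinct
words of length $n$ the sums in that lemma differ by
$N^{-n}|k_1v_1+k_2v_2|$, with integers $|k_i|<N^n$ which are not both
zero. Let $q$ be the denominator of a convergent of the irrational number
$v_1/v_2$, and choose $n$ with $N^n\le q<N^{n+1}$. By the best
approximation property of convergents,
$|k_1v_1/v_2+k_2|\ge1/(2q)$ for all such $k_1,k_2$. So for infinitely
many $n$ the differences are at least $|v_2|N^{-2n-1}/2$, and Lemma
\ref{Lsh} applies.

Put $\eta=\kappa\eps/4$. The cells of side $N^{-k}$ which meet a strip
$\{\psi\in I\}$ with $|I|\le2N^{-k}$ are mapped by $\psi$ into an
interval of length $4N^{-k}$. So, by Lemma \ref{Lsh} with $\eta/2$, we
can fix $k\ge1$ such that for every such strip
\begin{equation}\label{strip}
\sum p_{w_1}\cdots p_{w_k}\le N^{-k(1-\eta)},
\end{equation}
the sum being over the words whose cell in $F_\infty$ meets the strip.

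Take an open Euclidean disc about $\xi_0$ in which
$|\nabla\Phi-v|\le N^{-k}$, and let $\Omega$ be its intersection with
$F$. Let $\vp$ be a $1$-Lipschitz function on $\R^2$ which equals $\Phi$
in the disc. Then $D_0=D\cap\Omega$. Let $S^0$ be a cell containing
$\xi_0$, whose side $L_0$ is so small that $S^0$ is admissible and
$B(z,L_0)\sub\Omega$ for all $z\in S^0$. The cells of side $L_0$
containing $\xi_0$ cover a neighbourhood of $\xi_0$ in $F$.

In a cell $S\sub S^0$ of side $L$, the oscillation of $\Phi-\psi$ is at
most $2LN^{-k}$. So $S\cap\{\Phi=0\}$ lies in a strip $\{\psi\in I\}$
with $|I|\le2LN^{-k}$. Let ${\cal Q}_n$ be the family of cells
$S^0_{w_1\ldots w_{kn}}$ which meet $\{\Phi=0\}$. Their side is
$r_n=L_0N^{-kn}$. Rescaling (\ref{strip}) and using induction, we get
\begin{equation}\label{curve}
\sum_{{\cal Q}_n}p_{w_1}\cdots p_{w_{kn}}\le N^{-kn(1-\eta)}.
\end{equation}

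{\sc Step 3.} Let $S\sub S^0$ be a cell of side $L$ and let $z\in S_w$.
Within $B(z,L/4)$, the inequality $\vp<\vp(z)+L/N$ implies
$\psi<\psi(z)+2L/N$. So (\ref{loc}) gives
\[
V(z,L/N)\le c_*f(w)V(z,L).
\]
For $Q=S^0_{w_1\ldots w_{kn}}$ put $V_Q=\sup_{z\in Q}V(z,r_n)$. Iterating
the last inequality,
\[
V_Q^\kappa\le C(c_*^\kappa\Sigma)^{kn}p_{w_1}\cdots p_{w_{kn}} .
\]
By (\ref{fixN}) and (\ref{curve}),
\begin{equation}\label{main}
\sum_{Q\in{\cal Q}_n}V_Q^\kappa\le Cr_n^{\,1-d+\kappa(\gamma+\eps/2)}.
\end{equation}

{\sc Step 4.} By (\ref{main}), at most $Cr_n^{1-d+\kappa\eps/4}$ cells of
${\cal Q}_n$ satisfy $V_Q>r_n^{\gamma+\eps/4}$. The points which lie in
such a cell for infinitely many $n$ form a set of dimension at most
$d-1-\kappa\eps/4$. Let $\xi\in S^0\cap\{\Phi=0\}$ be outside this set.
By monotonicity, $V(\xi,r)=O(r^{\gamma+\eps/4})$ as $r\to0$.

Let $h$ be as in (a). Decreasing $R$, we may assume that
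$B(\xi,R)\sub\Omega$. Put $T=\tau_{D\cap B(\xi,R)}$. For the process
started at $x\in D\cap B(\xi,R/2)$, we have $h(X_T)=0$ unless
$\tau_{B(x,R/2)}\le T$. By (\ref{esc}) and Lemma \ref{Lhit}(i),
\[
|h(x)|\le c\,\|h\|_\infty R^{-\beta}E^xT\le Cu_{D_0}(x)
\le CV(\xi,2\vr(x,\xi)).
\]
This is the estimate in (a), with $\eps/4$.

Let $\alpha=2$. Each $Q\in{\cal Q}_n$ is covered by boundedly many balls
of radius $r_n/4$ centred in $Q$. So (\ref{omup}) gives
$\omega_0(Q)\le c\,r_n^{d-d_w}V_Q$. Since $\gamma=d_w-1$, it follows from
(\ref{main}) that
\[
\sum_{Q\in{\cal Q}_n}\omega_0(Q)^\kappa
\le Cr_n^{-(1-\kappa)(d-1)+\kappa\eps/2}.
\]
By Lemma \ref{Ldim}, the restriction of $\omega_0$ to $S^0$ is carried by
a set of dimension at most $d-1-\kappa\eps/2$. By (\ref{ac}), the same
set carries the restriction of $\omega_D^x$ to $S^0$, for every $x\in D$.

Countably many neighbourhoods of this kind cover $\Gamma$. Let $\Gamma_0$
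be the part of $\Gamma$ lying in the union of the exceptional sets and
carriers just found. If $\Phi$ is affine, then $v$, and hence $\eps$, is
the same at all points. The proof is complete.
\end{proof}

\begin{rem*}
The decay can also be slower than the mean-square rate. For the linear
functions of Lemma \ref{Lcarpet} and $\alpha<2$, Theorem \ref{T1}(a) and
(\ref{L1}) give
\[
\sup_BV(\cdot,r)\ge\frac{\int_BV(x,r)^2\,d\mu(x)}{\int_BV(x,r)\,d\mu(x)}
\ge C^{-1}r^{\alpha d_w/4-\eps}.
\]
For $\alpha=2$ the same quotient is of order $r$, and $1<d_w/2$. So on
the carpet no single power of the distance describes the decay uniformly
over a family of parallel lines.

Theorem \ref{T2} says nothing about an individual line of rational slope.
In particular, it does not cover the sides of the regions considered in
\cite{St}. The typical decay exponent and the exact dimension of harmonic
measure also remain unknown.
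\end{rem*}

\end{document}
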